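# Sample-Budget Tradeoffs for Online Resource Allocation

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine how much data is needed for near-optimal online resource allocation. Requests for $m$ resources come from $n$ unknown, independent, non-identical distributions and arrive in adversarial order. Each distribution is sampled once in advance with probability $p$, and every resource has budget at least $B$. We prove that the best competitive ratio is

$$1-\Theta\Big(\min\Big\{1,\sqrt{\tfrac{\log(2m)}{pB}}\Big\}\Big)$$

for all $m$, $p$ and $B$. With one sample per distribution, budgets of order $\varepsilon^{-2}\log(2m)$ are therefore necessary and sufficient for a $(1-\varepsilon)$-approximation. This improves the $\tilde O(\varepsilon^{-6})$ bound of Ghuge, Singla and Wang (STOC 2025), and it matches what is possible with known distributions. The algorithm runs in polynomial time and tolerates an adversary who sees all requests, samples and coins. A variant is truthful in expectation, at the cost of replacing $\log(2m)$ by $\log(2m/\varepsilon)$.

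## 1 Introduction

An allocator with limited supplies must hold some of them back for demand it has not yet seen. How much does it need to know about that demand? We study this question in **Online Resource Allocation**. There are $n$ requests and $m$ resources. Each request presents a menu of options, and each option has a value and consumes at most one unit of each resource. The algorithm picks an option irrevocably and must respect every budget. It seeks a $(1-\varepsilon)$ fraction of the expected hindsight optimum.

The requests are independent, but their distributions are unknown and may all differ. Two things can help the algorithm:

- **Samples.** Before the arrivals, it sees one independent draw from each distribution with probability $p$. The case $p=1$ is the single-sample model.
- **Budget.** Every resource has at least $B$ units, so a large $B$ makes each mistake less costly.

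If requests arrive in uniformly random order, budgets of order $\varepsilon^{-2}\log m$ suffice [KRTV14, AD15]. Such budgets are necessary even for a known i.i.d. distribution [DJSW19]. Non-identical distributions in adversarial order are harder, since past arrivals say nothing about future ones. Ghuge, Singla and Wang [GSW25] gave the first single-sample $(1-\varepsilon)$-approximation in this setting, with budgets $\tilde O(\varepsilon^{-6})$. This leaves a polynomial gap, and it suggests a broader question.

> **The sample-budget tradeoff.** *Which pairs $(p,B)$ permit a $(1-\varepsilon)$-approximation? In particular, does a single sample require larger budgets than full knowledge of the distributions?*

We answer both parts up to constant factors. Only the product $pB$ matters, and a single sample is as useful as full knowledge.

### 1.1 Learnability of Online Resource Allocation

**Sample-budget tradeoffs.** A $(1-\varepsilon)$-approximation exists when $pB$ is at least a large constant times $\varepsilon^{-2}\log(2m)$ [Theorem 3.1]. For small $\varepsilon$, none exists when $pB$ is below a small constant times this quantity [Theorem 3.9]. Neither bound depends on $n$ or on the range of values.

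Point masses are allowed as distributions. The upper bound thus also covers an arbitrary request sequence of which a random $p$ fraction is shown in advance.

**The single-sample endpoint.** The table lists the required budgets for $p=1$. The previous upper bounds are the best we know of, and they hide polylogarithmic factors.

| Algorithms | Previous upper bound | Previous lower bound | Our bound |
|---|---|---|---|
| General | $\tilde O(\varepsilon^{-6})$ [GSW25] | $\Omega(\varepsilon^{-2}\log m)$ [DJSW19] | $\Theta(\varepsilon^{-2}\log(2m))$ [Theorems 3.1, 3.9] |
| Truthful | $\tilde O(\varepsilon^{-6})$ [GSW25] | $\Omega(\varepsilon^{-2}\log m)$ [by inclusion] | $O(\varepsilon^{-2}\log(2m/\varepsilon))$ [Theorem 4.1] |

The general bound has no $\log(1/\varepsilon)$ factor. It extends the $1-O(1/\sqrt B)$ single-sample guarantee of Azar, Kleinberg and Weinberg [AKW14], which concerns one resource and unit demands.

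**Remark (Scope).** The algorithm of [GSW25] posts item prices and is robust to corruptions. We claim neither property. Our truthful mechanism uses lotteries, and its budget bound is tight when $m\ge\varepsilon^{-\Omega(1)}$. For smaller $m$, a gap of at most $O(\log(1/\varepsilon))$ remains for truthful mechanisms.

### 1.2 Technical Overview

**Upper bounds: a reverse martingale over sample prefixes.** Our load bound is in the style of the multiplicative-accuracy DKW inequality of Jin, Tang, Wang and Zhang [JTWZ26]. They reveal a sample backward while shrinking a threshold. The points that remain are uniformly placed, so their normalized count is a martingale. One exponential moment then controls relative errors at all prices, with no union bound.

With $m$ resources, controlling all price vectors would cost a factor polynomial in $m$. We apply a similar backward argument to a shrinking random prefix of the samples. The algorithm has four steps.

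1. *Simulating a random order.* We shuffle the samples and solve a scaled linear program on each prefix, as in [KRTV14]. This gives each sample a *shadow option*. A real request takes its own sample's place in the corresponding program and receives a *tentative option*. A reverse martingale bounds the shadow loads. A forward martingale transfers the bound to the tentative loads. Neither argument involves the real arrival order.
2. *Setting aside large requests.* A small reserve serves the few requests whose values exceed almost all sampled values.
3. *Estimating the scale.* The total shadow value, without its largest term, is a scale estimate with bounded second moment.
4. *Protecting valuable demand.* For each resource, we group options by value per unit and give each group a quota predicted from the shadow options.

Step 1 alone gives budgets $O(p^{-1}\varepsilon^{-2}\log(2m/\varepsilon))$. Steps 2–4 remove the $\log(1/\varepsilon)$. They resemble the dyadic localization that [JTWZ26] use for MHR distributions. Groups with higher value per unit have smaller loads, so they can be given stronger guarantees at a geometrically decreasing cost.

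**Lower bounds.** We use the complementary consumption vectors of [AWY14] to embed about $\log m$ forecasting problems. Each has a hidden demand level that a rate-$p$ sample cannot identify.

### 1.3 Further Related Works

**Allocation from samples.** Azar, Kleinberg and Weinberg [AKW14] convert order-oblivious secretary algorithms into single-sample algorithms. The algorithm we simulate is not order-oblivious. Gupta, Kehne and Levin [GKL24] feed shuffled samples to a random-order algorithm for covering problems. Models that reveal a random fraction of the input appear in [KNR22, AFGS22]. Recent constant-factor results with samples include [RS26] for combinatorial auctions and [OAI26] for matroids.

**Origins of the techniques.** The prefix programs, their backward analysis and the scaling argument in Lemma 3.4 follow [KRTV14]. Comparing a sequence with conditionally independent copies is the method of tangent sequences [dlPG99]. Forward and reverse martingales are combined for PAC learning in [ACSZ23]. Our quotas resemble the protection levels of revenue management [Lit72].

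## 2 Preliminaries

We write $[n]=\{1,\dots,n\}$, $x_+=\max\{x,0\}$, and $\|X\|_q=(\mathbb E|X|^q)^{1/q}$ for a random variable $X$. Logarithms are natural unless a base is shown.

### 2.1 Probability

If $\mathbb P[X>x]\le e^{-\theta x}$ for all $x\ge0$, then integrating the tail gives, for every $s\ge0$,

$$\|X_+\|_2\le\frac{\sqrt2}{\theta},\qquad \|(X-s)_+\|_3\le\frac2\theta\,e^{-\theta s/3}.\tag{1}$$

We also use Maclaurin's inequality. For nonnegative $x_1,\dots,x_N$ and a uniformly random $k$-subset $T$, it states that $\mathbb E\prod_{i\in T}x_i\le(\frac1N\sum_i x_i)^k$.

### 2.2 Online Resource Allocation

An *option* $o$ has a value $v(o)\ge0$ and a consumption vector $a(o)\in[0,1]^m$. A *menu* $R$ is a finite set of options containing the null option $\mathbf 0$, which has no value and no consumption. Let $h(R)=\max_{o\in R}v(o)$.

Request $t\in[n]$ has menu $R_t\sim D_t$, where $\mathbb E\,h(R_t)<\infty$. Its *sample* $S_t$ is a fresh draw from $D_t$ with probability $p\in(0,1]$, and is the null menu $\{\mathbf 0\}$ otherwise. All these variables are independent.

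The algorithm knows $n$, $p$, the budgets and $S_1,\dots,S_n$. Each arrival reveals a pair $(t,R_t)$. The arrival order may depend on all menus, samples and coins. By scaling down consumptions, we may assume that every budget equals $B\ge1$. Throughout,

$$\ell=1+\log m,\qquad \delta=\sqrt{\frac{\ell}{pB}}.$$

Let $\mathrm{OPT}$ be the expected hindsight optimum. An *ex-ante rule* maps each pair $(t,R_t)$ to a lottery over $R_t$. Let $U(b)$ be the supremum of the expected value over rules whose expected consumption is at most $b\in\mathbb R_+^m$, and put $U=U(B,\dots,B)$. Conditioning the hindsight allocation on each $R_t$ shows that $U\ge\mathrm{OPT}$.

**Claim 2.1 (Dual Prices).** *There is $\lambda\in\mathbb R_+^m$ such that $u(R)=\max_{o\in R}\big(v(o)-\langle\lambda,a(o)\rangle\big)$ satisfies*

$$B\|\lambda\|_1+\sum_t\mathbb E\,u(R_t)\le U.$$

*Proof.* The function $U(\cdot)$ is finite, concave and nondecreasing, so it has a supergradient $\lambda\ge0$ at $(B,\dots,B)$. Consider the rule that picks an option attaining $u(R_t)$. Let $V$ be its expected value and $b$ its expected consumption. Then $V\le U(b)\le U+\langle\lambda,b\rangle-B\|\lambda\|_1$, while $V-\langle\lambda,b\rangle=\sum_t\mathbb E\,u(R_t)$. ∎

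These prices appear only in the analysis. We have $u\ge0$, and every $o\in R$ satisfies

$$v(o)\le\langle\lambda,a(o)\rangle+u(R)\le\|\lambda\|_1+u(R).\tag{2}$$

### 2.3 Information Theory

Pinsker's inequality bounds total variation distance by $\sqrt{\mathrm{KL}/2}$. The KL divergence from Bernoulli$(x)$ to Bernoulli$(y)$ is at most $(x-y)^2/(y(1-y))$.

## 3 General Algorithms

### 3.1 Overview of the Section

Section 3.2 gives an algorithm with relative loss $O(\delta)$. Section 3.3 shows that a loss of $\Omega(\min\{1,\delta\})$ is unavoidable. The concentration inequalities are proved in Appendix A.

### 3.2 Upper Bound

**Theorem 3.1 (Upper Bound).** *There are an absolute constant $C$ and an online algorithm that always respects the budgets and has expected value at least $(1-C\delta)U$. For explicitly listed menus, it runs in polynomial time.*

By taking $C\ge100$, we may assume $\delta\le1/100$. We will repeatedly use

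$$1\le\frac1p\le\delta^2B,\qquad \frac{\ell}{p\delta}=\delta B,\qquad \frac1\delta\le\delta pB.\tag{3}$$

Step 1 has a parameter $\eta\in(0,1)$, and its lemmas hold for every $\eta$. In Steps 2–4 we set $\eta=50\delta$.

#### 3.2.1 Step 1: Simulating a Random Order

Draw a uniformly random permutation $\pi$ of $[n]$, and set

$$b_i=(1-\eta)\,pB\,\frac in.$$

Given $i$ indexed menus, the *prefix program* chooses one lottery per menu. It maximizes the total expected value, subject to expected consumption at most $b_i$ on each resource. Fix an optimal solution as a measurable function of the indexed menus. Ties are thus broken without reference to their order under $\pi$.

For $t=\pi(i)$, we draw two options.

- The **shadow option** $\hat o_t$ comes from the lottery of index $t$ in the program on $S_{\pi(1)},\dots,S_{\pi(i)}$. Let $V_i$ be the optimal value of this program.
- The **tentative option** $o_t$ comes from the lottery of index $t$ in the same program with $S_t$ replaced by $R_t$.

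The draws use independent coins attached to the indices. Shadow options are computed in advance, and $o_t$ is computed when $t$ arrives. None of them depends on the arrival order. Define the loads

$$Y_j=\sum_t a_j(\hat o_t),\qquad L_j=\sum_t a_j(o_t).$$

We use two filtrations. Let $\mathcal F_i$ be generated by $\pi$ and by the menus, samples and options of $\pi(1),\dots,\pi(i)$. Let $\mathcal G_i$ be generated by all samples, the indices $\pi(i+1),\dots,\pi(n)$, and the shadow options of those indices. The information in $\mathcal G_i$ grows as $i$ decreases.

**Lemma 3.2 (Forward and Backward Laws).** *Let $t=\pi(i)$.*

1. *Given $\mathcal F_{i-1}$, the options $o_t$ and $\hat o_t$ are independent. The law of $\hat o_t$ is the mixture of the law of $o_t$, with weight $p$, and the point mass at $\mathbf 0$.*
2. *We have $\mathbb E[v(\hat o_t)\mid\mathcal G_i]=V_i/i$, and $\mathbb E[a_j(\hat o_t)\mid\mathcal G_i]\le(1-\eta)pB/n$ for every $j$.*

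*Proof.* Given $\mathcal F_{i-1}$, both options are obtained by applying the same randomized map, with independent coins, to $R_t$ and to $S_t$. These menus are independent of each other and of $\mathcal F_{i-1}$. The map sends the null menu to $\mathbf 0$. This proves part 1.

The σ-algebra $\mathcal G_i$ determines the set $\{\pi(1),\dots,\pi(i)\}$, and hence the solution of its program. The later shadow options do not depend on the order within this set. So $\pi(i)$ is conditionally uniform on the set. Its expected value and consumption are a $1/i$ share of the solution's totals, which proves part 2. ∎

These two laws give the following bounds.

**Lemma 3.3 (Multiplicative Accuracy of Loads).** *Let $\kappa\in(0,1]$ and $x\ge0$.*

1. *For every resource $j$,*
$$\mathbb P\big[Y_j>(1+\kappa)(1-\eta)pB+x\big]\le e^{-\kappa x}.$$
2. *For every fixed measurable map $f$ from options to $[0,1]$ with $f(\mathbf 0)=0$,*
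$$\mathbb P\Big[\sum_tf(o_t)>\frac{1+2\kappa}{p}\sum_tf(\hat o_t)+x\Big]\le e^{-p\kappa x/3}.$$

The proof is in Appendix A. We next show that the tentative options have nearly optimal value.

**Lemma 3.4 (Tentative Value).** $\mathbb E\sum_tv(o_t)\ge(1-\eta-6\delta)U$.

*Proof.* Lemma 3.2 gives $\mathbb E\,v(o_{\pi(i)})=\mathbb E[V_i]/(pi)$. Put $\beta=pBi/n$, so that $\sqrt{\ell/\beta}=\delta\sqrt{n/i}$. It suffices to show

$$\mathbb E[V_i]\ge\frac{pi}{n}\Big(1-\eta-3\sqrt{\ell/\beta}\Big)U,\tag{4}$$

because $\frac1n\sum_i\sqrt{n/i}\le2$. The inequality is trivial for $\beta<\ell$, so assume $\beta\ge\ell$.

Take an ex-ante rule with expected consumption at most $B$ on each resource, and apply it to the samples indexed by $T=\{\pi(1),\dots,\pi(i)\}$. Let $\Lambda_j$ be the resulting fractional load on resource $j$. Scaling all non-null probabilities by $b_i/\max\{b_i,\Lambda_1,\dots,\Lambda_m\}$ gives a feasible solution of the prefix program.

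Fix $t$ and condition on $t\in T$. Let $\Lambda_j^{-t}$ be the load without $t$, and let $H=\max\{\beta,\Lambda_1^{-t},\dots,\Lambda_m^{-t}\}$. The scaling factor is at least $b_i/(1+H)$, and $H$ is independent of $S_t$.

Let $\mu_{sj}$ be the expected fractional consumption of resource $j$ by sample $s$, so that $\sum_s\mu_{sj}\le pB$. Convexity and Maclaurin's inequality give, for $\kappa\in(0,1]$,

$$\mathbb E\,e^{\kappa\Lambda_j^{-t}}\le\mathbb E\prod_{s\in T\setminus\{t\}}\big(1+(e^\kappa-1)\mu_{sj}\big)\le e^{(e^\kappa-1)\beta}.$$

Here we used $(i-1)/(n-1)\le i/n$; the product is empty when $i=1$. Hence $\mathbb E\,e^{\kappa H}\le(m+1)e^{(e^\kappa-1)\beta}$. By Jensen's inequality and $\log(m+1)\le\ell$, we have $\mathbb EH\le\ell/\kappa+(1+\kappa)\beta$.

Choosing $\kappa=\sqrt{\ell/\beta}$ yields $1+\mathbb EH\le\beta+3\sqrt{\ell\beta}$. A second use of Jensen's inequality gives

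$$\mathbb E\frac{b_i}{1+H}\ge\frac{1-\eta}{1+3\sqrt{\ell/\beta}}\ge1-\eta-3\sqrt{\ell/\beta}.$$

Index $t$ lies in $T$ with probability $i/n$, and it is sampled with probability $p$. Summing over $t$ and taking the supremum over rules proves (4). ∎

#### 3.2.2 Step 2: Setting Aside Large Requests

Let $\bar h$ be the second largest of $h(S_1),\dots,h(S_n)$, padding the list with zeros if necessary. A request is *large* if $h(R_t)>\bar h$, and *ordinary* otherwise. The first $\lfloor\delta B\rfloor$ large requests receive their most valuable options. Later large requests are rejected.

**Lemma 3.5.** *The expected tentative value of rejected large requests is at most $4\delta U$.*

*Proof.* Let $N$ count the large requests. Let $\bar h_{-t}\le\bar h$ be the second largest sample value when index $t$ is omitted. At most two indices satisfy $h(S_t)>\bar h_{-t}$, so

$$p\,\mathbb EN\le\sum_tp\,\mathbb P[h(R_t)>\bar h_{-t}]=\sum_t\mathbb P[h(S_t)>\bar h_{-t}]\le2.$$

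If a large request $t$ is rejected, then at least $\lfloor\delta B\rfloor\ge\delta B/2$ other requests are large. This event is independent of $R_t$. By Markov's inequality and (3), its probability is at most $4/(p\delta B)\le4\delta$. By (2), the expected loss is at most

$$\|\lambda\|_1\,\mathbb EN+4\delta\sum_t\mathbb E\,u(R_t)\le2\delta^2B\|\lambda\|_1+4\delta\sum_t\mathbb E\,u(R_t)\le4\delta U.\qquad∎$$

#### 3.2.3 Step 3: Estimating the Scale

Define

$$Z_0=\frac1p\Big(\bar h+\sum_tv(\hat o_t)-\max_tv(\hat o_t)\Big).$$

If $Z_0>0$, let $Z$ be the least integer power of two that is at least $Z_0$. If $Z_0=0$, set $Z=0$. In that case ordinary requests have no value, and we reject them.

**Lemma 3.6.** $\|Z\|_2\le6U$.

*Proof.* Write $u_t=u(S_t)$, $M=\max_tu_t$ and $\Sigma=\sum_tu_t-M$. The squares of the terms in $\Sigma$ sum to at most $M\Sigma$. Therefore

$$\sum_{s\ne t}u_su_t\ge2M\Sigma+\Sigma^2-M\Sigma\ge\Sigma^2.$$

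By independence, $\|\Sigma\|_2\le\sum_t\mathbb Eu_t=p\sum_t\mathbb E\,u(R_t)$.

Apply (2) to every index except one that attains $M$. This gives

$$\bar h\le\|\lambda\|_1+\Sigma,\qquad \sum_tv(\hat o_t)-\max_tv(\hat o_t)\le\sum_j\lambda_jY_j+\Sigma.$$

Lemma 3.3(1) with $\kappa=\delta$, together with (1) and (3), gives $\|Y_j\|_2\le(1+\delta)pB+\sqrt2/\delta\le2pB$. Since $pB\ge1$,

$$\|Z_0\|_2\le2\sum_t\mathbb E\,u(R_t)+3B\|\lambda\|_1\le3U.$$

Finally, $Z\le2Z_0$. ∎

#### 3.2.4 Step 4: Protecting Valuable Demand

We first define quotas for a fixed scale $z>0$. Let $\bar r$ be the largest integer with $2^{\bar r}\delta\le1$. For $0\le r\le\bar r$, put

$$\kappa_r=2^r\delta,\qquad s_r=\frac{9(\ell+r)}{p\kappa_r}.$$

Suppose $a_j(o)>0$. The *class* of $o$ at resource $j$ is the least $r\in\{0,\dots,\bar r\}$ with

$$v(o)\le4^{r+1}\frac zB\,a_j(o).$$

The class is $\infty$ if no such $r$ exists. Let $Y_{jr}$ and $L_{jr}$ be the parts of $Y_j$ and $L_j$ contributed by class $r$. The quotas are

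$$c_{jr}=\frac{1+2\kappa_r}{p}Y_{jr}+s_r+1\quad(1\le r\le\bar r),\qquad c_{j0}=(1-2\delta)B-\sum_{r=1}^{\bar r}c_{jr}.$$

The algorithm uses these definitions with $z=Z$ and keeps two kinds of counters for the ordinary requests that have arrived:

- their total tentative value, with limit $Z/\delta$;
- for each resource $j$ and finite class $r$, their total tentative load in that class, with limit $c_{jr}$.

An ordinary request first updates the counters. It receives $o_t$ if the value counter and all its finite-class counters are within their limits. Otherwise it is rejected.

**Lemma 3.7 (Feasibility).** *When $Z=z>0$, every resource $j$ satisfies*

$$\sum_{r=1}^{\bar r}c_{jr}\le\frac1p\sum_{r=1}^{\bar r}Y_{jr}+30\delta B\le(1-2\delta)B.\tag{5}$$

*The algorithm never exceeds a budget.*

*Proof.* After removing the most valuable shadow option, the remaining shadow value is at most $pz$. An option of class $r\ge1$ has $v(o)>4^r(z/B)a_j(o)$. Hence the remaining class loads $Y'_{jr}$ satisfy $\sum_{r\ge1}4^rY'_{jr}\le pB$. Restoring the removed option gives

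$$\sum_{r=1}^{\bar r}Y_{jr}\le\frac{pB}4+1,\qquad \sum_{r=1}^{\bar r}\kappa_rY_{jr}\le\frac{\delta pB}2+1.$$

By (3), we have the three bounds

$$\frac2p\sum_{r=1}^{\bar r}\kappa_rY_{jr}\le2\delta B,\qquad \sum_{r=1}^{\bar r}s_r\le9\delta B\sum_{r\ge1}\frac{1+r}{2^r}=27\delta B,\qquad \bar r\le\frac1\delta\le\delta B.$$

They give the first inequality in (5). The second holds because $\frac14+\delta^2+30\delta\le1-2\delta$.

All quotas are therefore nonnegative, and the finite classes together use at most $(1-2\delta)B$ of resource $j$. An option of class $\infty$ has $v(o)>z\,a_j(o)/(\delta^2B)$, so the value limit restricts this class to $\delta B$ units. Large requests use at most $\delta B$ more. ∎

The next lemma bounds the rejected value one scale at a time. Fixing $z$ lets us apply Lemma 3.3 even though $Z$ depends on the samples.

**Lemma 3.8 (Loss at a Fixed Scale).** *There is an absolute constant $C_1$ with the following property. For each $z>0$, there is a random variable $X_z\ge0$ with $\|X_z\|_3\le C_1\delta$ such that, on $\{Z=z\}$ and for every arrival order, the rejected ordinary requests have total tentative value at most $zX_z$.*

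*Proof.* Using the classes at the fixed scale $z$, define

$$E_{jr}=\Big(L_{jr}-\frac{1+2\kappa_r}{p}Y_{jr}-s_r\Big)_+,\qquad E_j=\big(Y_j-(1+\delta)(1-\eta)pB-3\delta pB\big)_+.$$

Lemma 3.3 and (1) give

$$\|E_{jr}\|_3\le\frac{6\,e^{-\ell-r}}{p\kappa_r},\qquad \|E_j\|_3\le\frac{2e^{-\ell}}{\delta}.\tag{6}$$

Also let $f(o)=\min\{v(o)/(pz),1\}$, and set

$$T=p\sum_tf(o_t)-3\sum_tf(\hat o_t),\qquad E_*=(T+7-1/\delta)_+.$$

Lemma 3.3(2) with $\kappa=1$ gives $\mathbb P[T>x]\le e^{-x/3}$. By (1),

$$\|E_*\|_3\le6e^{-(1/\delta-7)/9}=O(\delta).$$

These estimates are unconditional. We now bound the loss on $\{Z=z\}$.

*Class counters.* Each option consumes at most one unit. So the requests rejected by counter $(j,r)$ have total load at most $(L_{jr}-c_{jr}+1)_+$ on resource $j$. Their value is at most $4^{r+1}z/B$ times this load. For $r\ge1$, the load bound equals $E_{jr}$.

For $r=0$, we use (5), $s_0=9\delta B$ and $1\le\delta B$ to get

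$$L_{j0}-c_{j0}+1\le L_{j0}+\frac1p\sum_{r=1}^{\bar r}Y_{jr}-(1-33\delta)B\le E_{j0}+\frac{1+2\delta}{p}Y_j-(1-42\delta)B.$$

Since $\eta=50\delta$, we have $Y_j\le E_j+(1-46\delta)pB$. The last expression is therefore at most $E_{j0}+2E_j/p$.

*Value counter.* Every ordinary request has $v(o_t)\le\bar h\le pz$. Also $\sum_tf(\hat o_t)\le2$, because the shadow options other than the most valuable one have total value at most $pz$. So the total tentative value $W$ of ordinary requests satisfies $W\le pz\sum_tf(o_t)\le z(T+6)$. The value counter rejects value at most $(W-z/\delta+pz)_+\le zE_*$.

*Summation.* We may therefore take

$$X_z=E_*+\frac4B\sum_{j=1}^m\Big(\frac{2E_j}{p}+\sum_{r=0}^{\bar r}4^rE_{jr}\Big).$$

By (6), Minkowski's inequality and $me^{-\ell}\le1$,

$$\|X_z\|_3\le\|E_*\|_3+\frac4{p\delta B}\Big(4+6\sum_{r\ge0}(2/e)^r\Big)=O(\delta).$$

The last step uses $1/(p\delta B)\le\delta$. ∎

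#### 3.2.5 Putting Everything Together

*Proof of Theorem 3.1.* Feasibility is Lemma 3.7. When $Z=0$, only the reserve is used. The algorithm solves at most $2n$ linear programs of polynomial size.

Every accepted request receives at least its tentative value. By Lemmas 3.4 and 3.5, it remains to bound the expected tentative value of rejected ordinary requests by $O(\delta)U$. We may assume $U>0$.

Let $z$ range over the integer powers of two. Lemma 3.8 and Hölder's inequality bound this loss by

$$\sum_zz\,\mathbb E\big[X_z\mathbf 1\{Z=z\}\big]\le C_1\delta\sum_zz\,\mathbb P[Z=z]^{2/3}.$$

Lemma 3.6 and Markov's inequality give $\mathbb P[Z=z]\le\min\{1,(6U/z)^2\}$. Hence the loss is at most

$$C_1\delta\sum_zz\min\big\{1,(6U/z)^{4/3}\big\}=O(\delta)U,$$

since the terms decrease geometrically on both sides of $z=6U$. ∎

### 3.3 Lower Bounds

The lower bound holds for a fixed, known arrival order and against the integral hindsight optimum.

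**Theorem 3.9 (Lower Bound).** *For all $m\ge1$, $B\ge1$ and $p\in(0,1]$, every algorithm has an instance with $\mathrm{OPT}>0$ on which its expected value is at most $\big(1-\frac1{250}\min\{1,\delta\}\big)\mathrm{OPT}$.*

We first construct the instances. Let $b=\lfloor B\rfloor$. Set $k=\min\{\lfloor\log_2m\rfloor,b\}$ if $m\ge2$, and $k=1$ if $m=1$. Put

$$K=\lfloor b/k\rfloor,\qquad \gamma=\tfrac18\min\{1,(pK)^{-1/2}\}.$$

Then $b/2\le kK\le b$. Either $K=1$ or $k\ge\ell/3$, so in both cases $\gamma\ge\frac18\min\{1,\delta/\sqrt3\}$.

There are $k$ groups of requests. Group $g$ has a hidden sign $\sigma_g\in\{-1,1\}$, together with $K$ deterministic *early* requests and $K$ *late* requests. A late request is active with probability $q_g=\frac12+\sigma_g\gamma$, and has the null menu otherwise. Let $N_g$ count the active late requests of group $g$. All early requests arrive first. Each non-null menu has a single non-null option, defined as follows.

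- **Case $m=1$.** Each option uses one unit. Early requests have value $1$, and late requests have value $2$.
- **Case $m\ge2$.** Index $2^k$ of the resources by $\omega\in\{0,1\}^k$. An early request of group $g$ uses one unit of each resource with $\omega_g=0$. A late request uses one unit of each resource with $\omega_g=1$. Both have value $2$. At the end come $b$ *filler* requests, each of value $3$ and each using one unit of every indexed resource.

If $m\ge2$, let $x_g$ be the number of early requests of group $g$ that the algorithm accepts. If $m=1$, let $x_1$ be $b$ minus that number.

**Lemma 3.10 (Cost of Forecast Errors).** *The hindsight optimum is at most $4b$. It exceeds the algorithm's value by at least $\sum_g|x_g-N_g|$.*

*Proof.* If $m=1$, the optimum is $b+N_1$. The algorithm earns at most $b-x_1+2\min\{x_1,N_1\}=b+N_1-|x_1-N_1|$.

If $m\ge2$, suppose the algorithm accepts $y_g\le N_g$ late requests of group $g$, and $\phi$ fillers. The largest resource load is $\phi+\sum_g\max\{x_g,y_g\}$, which must be at most $b$. So its value is at most

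$$3b+\sum_g\big(2x_g+2y_g-3\max\{x_g,y_g\}\big)\le3b+\sum_g\big(N_g-|x_g-N_g|\big).$$

In hindsight, taking $x_g=y_g=N_g$ and $\phi=b-\sum_gN_g$ earns $3b+\sum_gN_g\le4b$. ∎

**Lemma 3.11 (KL Divergence of Samples).** *Changing one sign $\sigma_g$ changes the law of the samples by at most $1/2$ in total variation.*

*Proof.* Only $K$ distributions change, and each is sampled with probability $p$. Even if the algorithm is told which distributions were sampled, the KL divergence is at most

$$pK\,\frac{4\gamma^2}{1/4-\gamma^2}\le18\,pK\gamma^2<\frac12.$$

Pinsker's inequality completes the proof. ∎

*Proof of Theorem 3.9.* Choose the signs independently and uniformly. The number $x_g$ depends only on the samples and the algorithm's coins. Given the signs, it is independent of $N_g$, so $\mathbb E|x_g-N_g|\ge\mathbb E|x_g-Kq_g|$.

The two possible values of $Kq_g$ differ by $2K\gamma$. By Lemma 3.11, the two corresponding laws of $x_g$ overlap in mass at least $1/2$. Averaging over the signs gives $\mathbb E|x_g-Kq_g|\ge K\gamma/2$.

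By Lemma 3.10, some fixed choice of signs has expected loss at least

$$\frac{kK\gamma}2\ge\frac{b\gamma}4\ge\frac\gamma{16}\,\mathrm{OPT}\ge\frac{\min\{1,\delta\}}{250}\,\mathrm{OPT}.\qquad∎$$

**Remark (Known Distributions).** Setting $\gamma=0$ gives a single instance, which the algorithm may know. For it, $\mathbb E|x_g-N_g|\ge\frac12\mathbb E|N_g-K/2|=\Omega(\sqrt K)$. The relative loss is then $\Omega(\min\{1,\sqrt{\ell/B}\})$, in line with [DJSW19]. Full knowledge therefore improves on Theorem 3.1 at $p=1$ by at most a constant factor in the loss.

## 4 Truthful Mechanisms

### 4.1 Overview of the Section

Now suppose that each request belongs to a risk-neutral buyer with quasilinear utility, who privately knows the values of its options. The admission rules of Steps 2–4 depend on reported values. We replace them with a stopping rule that the current report cannot affect.

### 4.2 Upper Bound

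**Theorem 4.1 (Truthful Upper Bound).** *There is an absolute constant $C$ such that the following holds for $\varepsilon\in(0,1/2]$. If $pB\ge C\varepsilon^{-2}\log(2m/\varepsilon)$, then some budget-feasible mechanism has expected welfare at least $(1-\varepsilon)U$. For every arrival order fixed in advance, it is truthful and individually rational in expectation.*

*Proof.* Run Step 1 with $\eta=\varepsilon/3$. While every resource has at least one unit left, give each arriving buyer its tentative option and charge its VCG price in its prefix program. This price is the optimal value of the program without the buyer, at the same budget, minus the value that the samples receive in the solution with the buyer. Once some resource has less than one unit left, reject all later buyers without charge.

*Incentives.* A buyer who is served has expected utility equal to the true objective value of the chosen solution, minus a quantity independent of its report. A truthful report maximizes this expression. The maximum is nonnegative, because assigning the buyer $\mathbf 0$ is feasible.

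*Loads.* Apply Lemma 3.3 with $\kappa=\eta/10$, using deviation $px$ in part 1, and deviation $x$ with $f=a_j$ in part 2. Except with probability $2e^{-p\kappa x/3}$,

$$L_j\le(1+5\kappa)(1-\eta)B+4x\le(1-\eta/2)B+4x.$$

Put $q=2\exp(-p\eta^2B/480)$. Taking $x=\eta B/16+y/4$ gives

$$\mathbb P\big[L_j>(1-\eta/4)B+y\big]\le q\,e^{-p\eta y/120}\qquad(y\ge0).$$

For large $C$, we have $p\eta B\ge120$. It follows that

$$\mathbb P\big[\max_jL_j>B-2\big]\le mq,\qquad \mathbb E(L_j-B)_+\le qB.$$

*Welfare.* Every buyer is served unless the event $\mathcal E=\{\max_jL_j>B-1\}$ occurs. On $\mathcal E$, the buyers other than $t$ have tentative load above $B-2$ on some resource. That event is independent of $R_t$ and has probability at most $mq$. By (2), the expected lost value is at most

$$\sum_j\lambda_j\,\mathbb E[L_j\mathbf 1_{\mathcal E}]+\sum_t\mathbb E[u(R_t)\mathbf 1_{\mathcal E}]\le(m+1)qB\|\lambda\|_1+mq\sum_t\mathbb E\,u(R_t)\le2mqU.$$

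For large $C$, both $2mq$ and $6\delta$ are at most $\varepsilon/3$. Lemma 3.4 completes the proof. ∎

## Appendix A: Multiplicative-Accuracy Inequalities for Loads

*Proof of Lemma 3.3.* Both parts use the convexity bound $e^{cy}\le1+(e^c-1)y$, valid for $y\in[0,1]$ and all real $c$.

*Part 1.* Let $\mu=(1-\eta)pB/n$. Lemma 3.2(2) gives

$$\mathbb E\big[e^{\kappa a_j(\hat o_{\pi(i)})}\mid\mathcal G_i\big]\le e^{(e^\kappa-1)\mu}.$$

Thus the process

$$M_i=\exp\Big(\sum_{k>i}\big(\kappa\,a_j(\hat o_{\pi(k)})-(e^\kappa-1)\mu\big)\Big)$$

is a supermartingale with respect to $\mathcal G_i$ as $i$ decreases from $n$ to $0$. Since $M_n=1$ and $e^\kappa-1\le\kappa(1+\kappa)$, we obtain

$$\mathbb E\,e^{\kappa Y_j}\le e^{\kappa(1+\kappa)(1-\eta)pB}.$$

Markov's inequality proves part 1.

*Part 2.* Let $\theta=p\kappa/(1+2\kappa)$, so that $p\kappa/3\le\theta\le1/3$. Then

$$e^\theta-1\le\frac\theta{1-\theta}\le\frac{p\kappa}{1+\kappa}\le p(1-e^{-\kappa}).$$

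For $t=\pi(i)$, let $\nu=\mathbb E[f(o_t)\mid\mathcal F_{i-1}]$. By Lemma 3.2(1),

$$\mathbb E\big[e^{\theta f(o_t)-\kappa f(\hat o_t)}\mid\mathcal F_{i-1}\big]\le\big(1+(e^\theta-1)\nu\big)\big(1-p(1-e^{-\kappa})\nu\big)\le1.$$

Iterating from $i=1$ to $n$ yields

$$\mathbb E\exp\Big(\theta\Big[\sum_tf(o_t)-\frac{1+2\kappa}p\sum_tf(\hat o_t)\Big]\Big)\le1.$$

Markov's inequality proves part 2. ∎

**AI Methodology Statement.** The results, proofs and text of this paper were produced by an AI system.
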